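# Gaussian waves and GOE statistics on random hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove large-genus forms of Berry's random wave conjecture and of the Bohigas–Giannoni–Schmit conjecture for Weil–Petersson random closed hyperbolic surfaces. With high probability, all but a vanishing fraction of the Laplace eigenfunctions in a bulk interval converge locally to the Gaussian wave of variance one. Seen from a random energy at the scale of the mean spacing, the spectrum converges to the GOE bulk process $\mathrm{Sine}_1$.

## 1. Introduction

Berry [Be] predicted that eigenfunctions of chaotic systems look like Gaussian waves. Bohigas, Giannoni and Schmit [BGS] predicted that their eigenvalues have random matrix statistics. Elon [El] constructed the Gaussian wave on the regular tree in order to study Berry's prediction in a model system, the random regular graph.

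That model is now well understood. Backhausz and Szegedy [BS] proved that its almost eigenvectors are Gaussian waves with some variance in $[0,1]$. He, Huang and Yau [HHY] obtained variance one at the spectral edge. He, Huang and Wang [HHW] obtained variance one and GOE statistics in the bulk.

Much less was known for the Laplacian on hyperbolic surfaces of large genus, where Abért, Bergeron and Le Masson [ABL] formulated Berry's conjecture. To my knowledge, the best previous results are the following.

* **Eigenfunctions:** quantum ergodicity [LS, ABL], Gaussianity of random superpositions of many eigenfunctions [ABL], and logarithmic sup-norm bounds [GLST].
* **Eigenvalues:** Weyl's law in logarithmically small windows [Mo], and GOE variance and a central limit theorem for smooth linear statistics when the genus tends to infinity *before* the window shrinks [Ru, RW].
* **Random covers:** polynomial sup-norm and rigidity bounds [PB].

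None of these identifies the distribution of an individual eigenfunction or reaches the scale of the mean spacing. We do both.

Let $S$ be a closed hyperbolic surface of genus $g$, chosen from the Weil–Petersson probability measure. Its area is $N=4\pi(g-1)$. Let $(\psi_j)$ be any real orthogonal eigenbasis of $\Delta\ge0$, with eigenvalues $\lambda_j$ and $N^{-1}\int\psi_j^2=1$.

A unit tangent vector $x$ of $S$ determines a covering map $p_x$ from the hyperbolic disc $\mathbb D$ to $S$. For a function $u$ on $S$, put $u^x=u\circ p_x$, and let $\mu_u$ be the law of $u^x$ for uniform $x$.

The *Gaussian wave* $W_\lambda$ is the centred Gaussian field on $\mathbb D$ whose covariance is the spherical function $\Phi_\lambda(y,y')$, with $\Phi_\lambda(y,y)=1$. The Plancherel density is $\varrho(\lambda)=\frac1{4\pi}\tanh(\pi\sqrt{\lambda-1/4})$ for $\lambda>1/4$. Fix a compact interval $I\subset(1/4,\infty)$ of positive length. It contains $(1+o(1))N\int_I\varrho$ eigenvalues with high probability.

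**Theorem 1 (Gaussian waves).** There are $\epsilon_g\to0$ such that the following holds with probability tending to one. Distances are Prokhorov distances between laws on $C^\infty(\mathbb D)$.

* (a) For every $j$ with $\lambda_j\in I$, the law $\mu_{\psi_j}$ is within $\epsilon_g$ of the law of $\sigma_jW_{\lambda_j}$, for some $\sigma_j\in[0,1]$.
* (b) One can take $\sigma_j=1$ for all but $\epsilon_gN$ of these indices.

**Theorem 2 (GOE statistics).** For fixed $S$ and $\lambda$ uniform in $I$, let $\Xi_S$ be the law of the point process
$$\sum_j\delta_{N\pi\varrho(\lambda)(\lambda_j-\lambda)}.$$
As $g\to\infty$, $\Xi_S$ converges in probability to the law of the $\mathrm{Sine}_1$ process of intensity $1/\pi$.

We do not prove that $\sigma_j=1$ for every $j$, nor Theorem 2 at a fixed energy.

### Results used

Besides textbook facts, including the Howe–Moore theorem, we use the following.

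**(A)** [Mi, Mo] We have $\lim_{\epsilon\to0}\limsup_g\mathrm{Prob}(\mathrm{sys}\,S<\epsilon)=0$. For each $r$, the fraction of $S$ with injectivity radius below $r$ tends to $0$ in probability.

**(B)** [AM, HMT] For each $\epsilon>0$, the first nonzero eigenvalue exceeds $1/4-\epsilon$ with probability tending to one.

**(C)** [BH, Theorem 1.5] Let $s$ be a random Nevanlinna function whose representing measure is a locally finite sum $\sum\delta_{t_j}$, extended by $s(\bar\omega)=\overline{s(\omega)}$. Suppose its values have all moments, and that for all $p\ge0$ and nonreal $\omega,\omega_1,\dots,\omega_p$,
$$\mathbb E\Big[(s(\omega)^2+s'(\omega)+1)\prod_as(\omega_a)+2\sum_a\partial_{\omega_a}\frac{s(\omega)-s(\omega_a)}{\omega-\omega_a}\prod_{b\ne a}s(\omega_b)\Big]=0.$$
Then $\sum\delta_{t_j}$ is $\mathrm{Sine}_1$ of intensity $1/\pi$. This is used only for Theorem 2.

**(D)** [St, Ch. II] For a Hilbert-space-valued measure $\nu$ on $\mathbb R$, let $\mathcal C^*\nu(\lambda)=\sup_{\eta>0}\|\int(E-\lambda-i\eta)^{-1}d\nu(E)\|$. Then $|\{\mathcal C^*\nu>L\}|\le C\|\nu\|_{TV}/L$, and $\mathcal C^*$ is bounded on $L^2$.

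### Method

The Weil–Petersson measure is almost invariant under a deformation of $S$ localized near a random point (§2). An invariant random eigenfunction whose law is regular under this deformation must be Gaussian (§3). A tilting argument applies this to all quasimodes (§4). Gaussianity of all quasimodes then yields a local law on every scale above $1/N$ (§5), which prevents loss of variance (§6) and gives the loop equations (§7).

Two ideas come from the graph case. One is to perturb an eigenvector by spectrally concentrated Gaussian noise [BS, HHW]. The other is to derive loop equations by averaging over Gaussian eigenvector marks [HHW]. The counting and switching arguments of those papers are not used.

## 2. Preliminaries

### 2.1 Conventions

Fix a small $\epsilon_0>0$ and a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $[0,\epsilon_0]$ and $1$ on $[2\epsilon_0,\infty)$. Let $\mathbb P$ be the Weil–Petersson measure weighted by $\chi(\mathrm{sys}\,S)$ and normalized. By (A), it suffices to prove both theorems under $\mathbb P$ for each $\epsilon_0$. Constants may depend on $\epsilon_0$, $I$ and test functions, but not on $g$.

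We write $\mathbb E_x$ for the average over $x$ alone. Pairings are bilinear, and $u(f)=\int uf$. On $\mathbb D$ we use the coordinate $\zeta$, the origin $o$, and geodesic polar coordinates $(r,\theta)$, with $r=|y|=d(o,y)$. Let $G=\mathrm{PSU}(1,1)$.

For a function or tensor $f$ on $\mathbb D$, let $f_x$ be its sum over the fibres of $p_x$. Thus $u^x(f)=\langle u,f_x\rangle$. Unfolding and the systole bound give
$$\mathbb E_xf_x(y)=N^{-1}\!\int f,\qquad (e^{-ar})_x\le C_a\ \ (a>1),\qquad \#\{\lambda_j\le E\}\le CN(1+E).\tag{2.1}$$
By (A), $N^{-1}\mathrm{tr}\,\phi(\Delta)\to\int\phi\varrho$ in probability for continuous $\phi(E)=O(E^{-2})$.

Let $R(z)$ and $R_{\mathbb D}(z)$ be the resolvents $(\Delta-z)^{-1}$ on $S$ and on $\mathbb D$. Put
$$R_+=R_{\mathbb D}(\lambda+i0),\qquad \kappa=\pi\varrho(\lambda),\qquad \Phi=\Phi_\lambda,$$
so that $\operatorname{Im}R_+=\kappa\Phi$. For $f\in C_c^\infty$, the function $R_{\mathbb D}(\lambda+i\eta)f$ and its derivatives are $O(e^{-r/2})$, uniformly in $0\le\eta\le1$.

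If $z$ is fixed and nonreal and the injectivity radius at $x$ tends to infinity, then
$$(R(z)f_x)^x\to R_{\mathbb D}(z)f\quad\text{locally smoothly}.\tag{2.2}$$
Indeed, every limit is an $L^2$ solution of $(\Delta-z)u=f$.

### 2.2 Invariant fields

A *field* is a random vector-valued distribution $u$ on $\mathbb D$ with $G$-invariant law. Laws converge if their finite-dimensional marginals do.

If $\|u\|^2\le MN$ on $S$, the law $\mu_u$ satisfies $\mathbb E|u(f)|^2\le M\|f\|_{L^1}^2$. The laws obeying this bound form a compact metrizable set, and for them $u(f)$ is defined for all $f\in L^1$. For eigenfunctions, elliptic regularity gives $\mathbb E|\nabla^ku(y)|^2\le C_k$, so convergence holds in $C^\infty(\mathbb D)$.

Let $\mathcal W_{\lambda,\Sigma}$ be the law of the $\mathbb R^n$-valued centred Gaussian field with covariance $\Sigma_{ij}\Phi_\lambda$, where $\Sigma\ge0$.

A *cylinder function* is $\varphi(u)=\varphi_0(u(f_1),\dots,u(f_k))$ with $\varphi_0\in C_b^\infty$ and $f_i\in C_c^\infty$. It satisfies
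$$|\mu_u(\varphi)-\mu_{u'}(\varphi)|\le CN^{-1/2}\|u-u'\|.\tag{2.3}$$
Let $\bar\varphi_u(y)$ be the average of $\varphi(u\circ\gamma)$ over $\gamma\in G$ with $\gamma o=y$.

A rotation-invariant $a\in L^2(\mu)$ defines a scalar field $a(\gamma o)=a(u\circ\gamma)$. The heat kernel acts on these elements as a self-adjoint semigroup. So $a$ has a spectral measure $\nu_a$, and $\mathbb E\,a(y)a(y')=\int\Phi_E(y,y')\,d\nu_a(E)$. Call $\mu$ *tempered* if every $\nu_a$ is supported in $\{0\}\cup[1/4,\infty)$.

The elements $a=\bar\varphi_u(o)$ are dense, and for them the Laplace transform of $\nu_a$ is continuous in $\mu$. This has three consequences.

* Limits of tempered laws are tempered.
* If $\liminf\lambda_1(S_g)\ge1/4$, every limit of laws $\mu_{u_g}$ is tempered and ergodic.
* By (B), limits of averaged laws $\mathbb E\mu_{u_g}$ are tempered whenever the law of $S_g$ has bounded density with respect to $\mathbb P$.

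### 2.3 Integration by parts on moduli space

We use the Riemannian description of Teichmüller space [Tr]. Tangent vectors at a hyperbolic metric $m$ are trace-free, divergence-free symmetric tensors $h$, called *TT tensors*. They are the real parts of holomorphic quadratic differentials. Up to a constant, the Weil–Petersson metric is their $L^2$ product.

Each geodesic lifts to a path $m_t$ of hyperbolic metrics with $\dot m_t$ TT. The area form is constant along this path. If $\dot m_0=h$, then $\dot\Delta=B_h$, where
$$B_hu=\langle h,\operatorname{Hess}u\rangle,\qquad \langle B_hu,u'\rangle=-\int h(\nabla u,\nabla u').$$

Transport unit vectors by $(m_t^{-1}m_0)^{1/2}$. This preserves the uniform measure, and $\dot x=-\frac12hx$. Let $D_h$ be the resulting derivative of quantities depending on $(S,x)$.

The covering $p_x$ moves along the divergence-free vector field $V$ on $\mathbb D$ with $\mathcal L_Vm=-p_x^*h$, $V(o)=0$ and $\nabla V(o)$ symmetric. Thus $D_hf_x=-(Vf)_x$. Integrating the equation for $V$ along geodesics, and using holomorphy to bound $h$ and $\nabla h$, gives
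$$\sup_{r\le T}|V|\le C_T\|p_x^*h\|_{L^1(r\le T+1)}.\tag{2.4}$$

By unfolding and the mean value property, there is $c_0>0$ such that, with $h_0=c_0\operatorname{Re}d\zeta^2$, the TT tensor $h_x=(h_0)_x$ satisfies $\langle h_x,h\rangle=h(x,x)$ for all TT tensors $h$. Since $|h_0|\asymp e^{-2r}$, (2.1) gives
$$|h_x|\le C,\qquad \mathbb E_x|h_x(y)|\le C/N.\tag{2.5}$$

Write $D=D_{h_x}$ and $B=B_{h_0}$. Let $v_x$ be the field $V$ attached to $h_x$ and $x$. As the injectivity radius at $x$ tends to infinity, $v_x$ converges locally to the solution of $\mathcal L_vm=-h_0$, which in complex notation is
$$v=\tfrac{c_0}{24}\big(\zeta^3-3\bar\zeta+3\zeta\bar\zeta^2-\zeta^2\bar\zeta^3\big).$$
This field is smooth on the closed disc and tangent to its boundary. It satisfies
$$\operatorname{div}v=0,\qquad [\Delta,v]=B,\qquad v(r)=-\tfrac{c_0}{12}|\zeta|(3-|\zeta|^2)\cos2\theta.\tag{2.6}$$

**Lemma 2.1.** There are $\delta_g\to0$ such that $|\mathbb E\,DF|\le\delta_g\|F\|_\infty$ for every isometry-invariant, locally Lipschitz function $F(S,x)$.

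*Proof.* Let $(h_\alpha)$ be an orthonormal basis of TT tensors. Along the geodesic with velocity $h_\alpha$, put $k_\alpha=\ddot m_0-h_\alpha^2$. Then $\frac d{dt}\dot m_t(x_t,x_t)=k_\alpha(x,x)$ at $t=0$. Let $k=\sum_\alpha k_\alpha$.

The one-form $h\mapsto\chi\,\mathbb E_x[F\,h(x,x)]$ has compact support in moduli space. Since $h_x=\sum_\alpha h_\alpha(x,x)h_\alpha$, its divergence is
$$\mathbb E_x\big[\chi\,DF+F\,D\chi+\chi F\,k(x,x)\big],$$
and this integrates to zero.

The derivative of the length of a closed geodesic is half the integral of $h$ along it, and $\|h\|_\infty\le C\|h\|$. Hence $\|\nabla\chi\|\le C$ and $\mathbb E_x|D\chi|^2\le C/N$. It remains to show that $\mathbb E\|k\|^2=o(N)$.

Differentiating $\operatorname{tr}\dot m_t=0$ shows that $k_\alpha$ is trace-free. The first variation of the energy $\iint|\dot m|^2$ in a TT direction $h'$ is $-2\iint\langle h',\ddot m-\dot m^2\rangle$. So $k_\alpha$ is orthogonal to the TT tensors.

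For a fixed vector field $X$, differentiate $\int\langle\dot m_t,\mathcal L_Xm_t\rangle=0$. Using $X|h|^2=2\langle h,\mathcal L_Xh\rangle-2\langle h^2,\mathcal L_Xm\rangle$, we get
$$\int\langle k,\mathcal L_Xm\rangle=\tfrac12\int\beta\operatorname{div}X,\qquad \beta=\sum_\alpha|h_\alpha|^2.$$

Being orthogonal to the TT tensors, $k$ is the trace-free part of some $\mathcal L_Xm$. In curvature $-1$, Bochner's formula gives
$$\|k\|^2=2\|\nabla X\|^2+2\|X\|^2\ge\|\operatorname{div}X\|^2.$$
Therefore $\|k\|\le\frac12\|\beta-c\|$ for every constant $c$.

Finally, $\beta(y)$ is four times the average of $h_x(x,x)$ over unit vectors $x$ at $y$. It is bounded, and it tends to a constant as the injectivity radius at $y$ tends to infinity. Now apply (A). ∎

## 3. A characterization of the Gaussian wave

**Proposition 3.1.** Let $\lambda>1/4$. Let $Z$ be a $\mathbb C^n$-valued field with $\Delta Z=\lambda Z$ and $\mathbb E|Z(o)|^2<\infty$. Suppose $Y=\operatorname{Im}Z$ has a tempered law, and put
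$$\dot Y=vY-\operatorname{Im}(R_+BZ).$$
If $|\mathbb E\,b'(Y)[\dot Y]|\le C\|b\|_\infty$ for all cylinder functions $b$, with a single constant $C$, then the law of $Y$ is a mixture of the laws $\mathcal W_{\lambda,\Sigma}$.

The proof constructs functionals that tend to zero while their derivatives tend to the defect in Stein's identity.

Write $\lambda=\frac14+\tau^2$ and $\alpha=-\frac12+i\tau$. We have $\Phi(r)=\operatorname{Re}(c_1e^{\alpha r})+O(e^{-5r/2})$ with $c_1\ne0$, and this expansion can be differentiated. Fix $\vartheta\in C_c^\infty(1,2)$ of integral one, and define the radial kernel
$$k_T=\lambda^{-1}\Delta\big[T^{-1}\vartheta(r/T)\operatorname{Im}(c_1e^{\alpha r})\big].$$

**Lemma 3.2.** Let $a$ be a scalar field obtained from a tempered law as in §2.2, and let $A$ be its spectral component at $\lambda$. As $T\to\infty$, in $L^2$,
$$\int k_Ta\to0,\qquad \int(vk_T)a\to L_A,$$
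where $\mathbb EL_A^2=c\,\mathbb EA(o)^2$ and $c=c(\lambda)>0$.

*Proof.* Both kernels have integral zero, so the spectral component at $0$ contributes nothing. By (2.6), they have the form $p(r)\cos l\theta$, with $l=0$ and $l=2$ respectively, where
$$p=e^{-r/2}\operatorname{Re}(e^{i\tau r}q),\qquad \operatorname{supp}q\subset[T,2T],\qquad |q^{(j)}|\le C_jT^{-1-j}.$$

Let $\phi_{t,l}(r)$ be the $l$-th Fourier coefficient of $(\cosh r-\sinh r\cos\theta)^{-1/2-it}$. By the addition formula, the second moment of $\int a\,p\cos l\theta$ is a constant times
$$\int\Big|\int p\,\phi_{t,l}\sinh r\,dr\Big|^2d\nu_a(\tfrac14+t^2).$$

The function $u=(\sinh r)^{1/2}\phi_{t,l}$ satisfies
$$-u''+(l^2-\tfrac14)(\sinh r)^{-2}u=t^2u,\qquad |u|\le C(1+r).$$
For $t$ near $\tau$, it is uniformly bounded on $r\ge1$, so the inner integral is bounded. Substituting the equation and integrating by parts gains a factor $C/(T|t^2-\tau^2|)$. Doing this twice bounds the inner integral by $CT^{-1}|t^2-\tau^2|^{-2}$. By dominated convergence, the contribution of $a-A$ tends to zero.

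The angular averages of $A$ and $A\cos2\theta$ are $A(o)\Phi(r)$ and $A_2\Phi_2(r)$. Here $\Phi_2=\Phi''-\coth r\,\Phi'$ is a nonzero multiple of $\phi_{\tau,2}$, and $\mathbb EA_2^2$ is a positive multiple of $\mathbb EA(o)^2$. The leading term of $\Phi_2$ is $\operatorname{Re}(c_1\alpha(\alpha-1)e^{\alpha r})$. Averaging the oscillations gives
$$\int k_T\Phi\sinh r\,dr\to0,\qquad \int k_T'\Phi_2\sinh r\,dr\to-\tfrac{\tau}4|c_1\alpha|^2\ne0.$$
Since $v(r)=-\frac{c_0}6(1+O(e^{-r}))\cos2\theta$, the lemma follows. ∎

*Proof of Proposition 3.1.* We have $\|BZ(y)\|_{L^2(\mathrm{Prob})}\le Ce^{-2|y|}$, so $\dot Y$ is well defined and locally square integrable. By (2.6), it is a $\lambda$-eigenfunction.

Let $\mathcal I$ be the invariant $\sigma$-algebra of $Y$. Fix a cylinder function $\varphi$ and put $\ell=\mathbb E[\varphi'(Y)\mid\mathcal I]$. For a $\lambda$-eigenfunction $u$, the average of $\ell[u\circ\gamma]$ over $\gamma o=y$ equals $d\cdot u(y)$, where $d_i=\ell[\Phi(o,\cdot)\mathbf e_i]$. Define
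$$a=\bar\varphi_Y-d\cdot Y,\qquad F_T(Y)=\int k_T\bar\varphi_Y.$$
By Lemma 3.2, $F_T\to0$ in $L^2$. Since $\int k_T\dot Y=\dot Y(o)\int k_T\Phi\to0$, we also have
$$F_T'(Y)[\dot Y]=\int_Gk_T(\gamma o)\,\big(\varphi'(Y\circ\gamma)-\ell\big)[\dot Y\circ\gamma]\,d\gamma+o_{L^1}(1).\tag{3.1}$$
We treat the two terms of $\dot Y$ separately.

*The term $R_+BZ$.* Its contribution is the imaginary part of a finite sum of expressions
$$\int BZ_i(y)\Big[\int_Gk_T(\gamma o)\,\xi(Y\circ\gamma)\,(R_+f)(\gamma^{-1}y)\,d\gamma\Big]dy,$$
where $\xi$ is bounded and $\mathbb E[\xi\mid\mathcal I]=0$. The deterministic weight in the bracket is at most $Ce^{|y|/2}$ times
$$T^{-1}e^{-|\gamma o|}\mathbf 1_{T\le|\gamma o|\le2T}.$$
This density has bounded mass and tends to zero uniformly. By Howe–Moore, the correlations of $\xi(Y\circ\gamma)$ vanish at infinity in $G$. So the bracket has $L^2$ norm $o(1)e^{|y|/2}$, uniformly in $y$. Since $\int e^{-3|y|/2}dy<\infty$, the contribution tends to zero in $L^1$.

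*The term $vY$.* Apply (2.4) around $y$. On a ball of fixed radius about $y$, the field $v$ differs by $O(e^{-2|y|})$ from a Killing field that agrees with it at $y$. The total contribution of this error to (3.1) tends to zero in $L^1$. For the Killing field, equivariance shows that the average over $\gamma o=y$ is $(va)(y)$. The contribution is therefore $\int k_T\,va=-\int(vk_T)a$, up to $o_{L^1}(1)$.

Thus $F_T'(Y)[\dot Y]\to-L_A$ in $L^1$, where $A$ is the $\lambda$-component of $a$.

Apply the hypothesis to $b(Y)\,\epsilon\sin(F_T/\epsilon)$. This is allowed by approximating $F_T$ with Riemann sums. Letting $T\to\infty$ gives $|\mathbb E\,b(Y)L_A|\le C_b\epsilon$. Since $\epsilon$ and $b$ are arbitrary and $L_A$ is a function of $Y$, we get $L_A=0$. Hence $A=0$.

For $E\in\mathcal I$, the variable $\mathbf 1_EY_j(o)$ lies in the $\lambda$-eigenspace, so it is orthogonal to $a(o)$. With $\Sigma_{ij}=\mathbb E[Y_i(o)Y_j(o)\mid\mathcal I]$, this says
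$$\mathbb E[\varphi(Y)Y_j(o)\mid\mathcal I]=\sum_i\Sigma_{ij}\,\mathbb E\big[\varphi'(Y)[\Phi(o,\cdot)\mathbf e_i]\mid\mathcal I\big].$$
By invariance, $o$ can be replaced by any point. Take $\varphi(Y)=\exp(it\sum_jY_j(f_j))$ and integrate against the $f_j$. The conditional characteristic function $\phi(t)$ then satisfies $\phi'=-t\phi\sum\Sigma_{ij}\Phi(f_i,f_j)$. So the conditional law of $Y$ is $\mathcal W_{\lambda,\Sigma}$. ∎

## 4. All quasimodes are Gaussian

**Proposition 4.1.** There are events $\Omega_g$ with $\mathbb P(\Omega_g)\to1$ and the following property. Suppose that, along a sequence of genera, $S_g\in\Omega_g$ and $u_g:S_g\to\mathbb R^n$ satisfy
$$\|u_g\|^2=O(N),\qquad \|(\Delta-\lambda)(\Delta+1)^{-1}u_g\|^2=o(N)$$
for some $\lambda>1/4$. Then every limit point of $\mu_{u_g}$ is some $\mathcal W_{\lambda,\Sigma}$.

Theorem 1(a) follows by compactness and Fatou's lemma.

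*Proof.* We first reduce to the following claim.

**Claim.** Fix $\lambda$, $n$ and a cylinder function $\varphi$ with $\mathcal W_{\lambda,\Sigma}(\varphi)\le0$ for all $\Sigma$. There is $\delta>0$ such that, with probability tending to one, no $u$ satisfies
$$\|u\|^2\le N,\qquad \|(\Delta-\lambda)(\Delta+1)^{-1}u\|^2\le\delta^2N,\qquad \mu_u(\varphi)\ge4.\tag{4.1}$$

By scaling, assume $\|u_g\|^2\le N$. The mixtures of the $\mathcal W_{\lambda,\Sigma}$ form a convex set. It is closed, because tightness of the fields implies tightness of $\Sigma$.

If $\mu$ is not such a mixture, Hahn–Banach gives a $\varphi$ as in the Claim with $\mu(\varphi)>4$. The Claim then excludes all limit pairs $(\lambda',\mu')$ with $|\lambda'-\lambda|<\delta/2$ and $\mu'(\varphi)>4$. Countably many of these open sets cover all the pairs that are not mixtures.

A diagonal argument gives events $\Omega_g$ on which every limit is a mixture. By (B), we can also require every limit to be ergodic. An ergodic law is extremal, so it is then a single $\mathcal W_{\lambda,\Sigma}$. It remains to prove the Claim.

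*Step 1: a free energy.* Let $\xi$ be $\mathbb R^n$-valued white noise on $S$, and let $z=\lambda+i\eta$ with $0<\eta\le1$ fixed. Put
$$Z=\epsilon\sqrt\eta\,R(z)\xi,\qquad Y=\operatorname{Im}Z,\qquad \mathcal H=\mu_Y(\varphi),\qquad \mathcal F(S)=\frac{\log\mathbb E_\xi e^{\Lambda\eta N\mathcal H}}{\Lambda\eta N}.$$
The resolvent is Hilbert–Schmidt, so $Z\in L^2(S)$. Also $N^{-1}\operatorname{tr}\operatorname{Im}R(z)$ is bounded for fixed $\eta$, and it converges in probability to a constant that is bounded uniformly in $\eta$.

Suppose $u$ satisfies (4.1). Shifting $\xi$ by $\sqrt\eta\,u/\epsilon$ shifts $Y$ by $u'=\eta\operatorname{Im}R(z)u$, and $\|u'-u\|\le C_\eta\delta\sqrt N$. The Cameron–Martin formula, Jensen's inequality and (2.3) give, with probability tending to one,
$$\mathcal F\ge4-C\epsilon-C_\eta\delta-\frac1{2\Lambda\epsilon^2}.$$
Fix $\epsilon$ small and then $\Lambda$ large, both independent of $\eta$. For $\delta=\delta(\eta)$ small, the right side is at least $3$. So it suffices to find one $\eta$ with $\mathbb P(\mathcal F\ge3)\to0$.

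Suppose instead that for every $\eta$ we have $\mathbb P(\mathcal F\ge3)\ge p_\eta>0$ along a subsequence. Let $\vartheta$ increase smoothly from $0$ on $(-\infty,2]$ to $1$ on $[3,\infty)$. Let $\mathbb Q$ be the law of $(S,\xi)$ with density proportional to
$$\vartheta(\mathcal F)\,e^{\Lambda\eta N(\mathcal H-\mathcal F)}.$$
Its $S$-marginal has density at most $1/p_\eta$. Nonnegativity of relative entropy gives $\mathbb E_{\mathbb Q}[\mathcal H\mid S]\ge\mathcal F\ge2$.

*Step 2: moments.* Given $S$, the relative entropy of the law of $\xi$ is at most $2\Lambda\eta N\|\varphi\|_\infty$. Since $\|\eta R(z)\|\le1$,
$$\log\mathbb E_\xi e^{\|\eta R(z)\xi\|^2/4}\le C\eta\operatorname{tr}\operatorname{Im}R(z).$$
The entropy inequality gives the first bound below, and the same argument gives the second:
$$\limsup_gN^{-1}\mathbb E_{\mathbb Q}\|Z\|^2\le C,\qquad N^{-1}\mathbb E_{\mathbb Q}\|(\Delta+1)^{-1}\xi\|^2\le C.\tag{4.2}$$
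Here $C$ does not depend on $\eta$.

*Step 3: the derivative of the tilt.* The area form is constant under our deformations, so we may keep $\xi$ fixed. Then $\langle DZ,u\rangle=-\langle Z,B_{h_x}R(z)u\rangle$.

By (2.1), the $L^2$ gradient of $\mathcal H$ in $Y$ is $J/N$ with $|J|\le C$. Bochner's formula gives $\|\operatorname{Hess}R(z)J\|\le C\sqrt N/\eta$. By (2.5), the variation of $Y$ contributes at most $C\eta^{-1}N^{-3/2}\|Z\|$ to $\mathbb E_x|D\mathcal H|$. By (2.4) and (2.5), the motion of the covering maps contributes at most $CN^{-3/2}\|Z\|$. Thus
$$\Lambda\eta N\,\mathbb E_x|D\mathcal H|\le C\Lambda\,\|Z\|/\sqrt N.$$
The essential point is that $\eta$ has cancelled.

Note that $D\mathcal F=\mathbb E_{\mathbb Q}[D\mathcal H\mid S]$. For a cylinder function $b$, apply Lemma 2.1 to
$$\vartheta(\mathcal F)\,\mathbb E_\xi\big[e^{\Lambda\eta N(\mathcal H-\mathcal F)}b(Y^x)\big].$$
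The derivative of $\vartheta(\mathcal F)$ contributes $O_\eta(1/N)$. We obtain
$$\limsup_g\big|\mathbb E_{\mathbb Q}\,b'(Y^x)[D(Y^x)]\big|\le C\|b\|_\infty,\tag{4.3}$$
with $C$ independent of $b$ and $\eta$.

*Step 4: the limit.* Unfolding $h_x$ gives
$$D\big(Z^x(f)\big)=-Z^x\big(B(R(z)f_x)^x+v_xf\big).$$
By Cauchy–Schwarz, the region $r>T$ contributes $O_\eta(e^{-T/2})$ in $L^1(\mathbb Q)$. By (2.2), we may therefore replace the test function by $BR_{\mathbb D}(z)f+vf$, with error $o(1)$ in $L^1(\mathbb Q)$. As $\eta\to0$, this function converges in $L^1(\mathbb D)$ to $BR_+f+vf$.

Take a subsequential limit of the law of $Z^x$, first as $g\to\infty$ and then as $\eta\to0$. Since $(\Delta-z)Z=\epsilon\sqrt\eta\,\xi$, (4.2) shows that the limit is a $\lambda$-eigenfunction of finite variance. It is tempered by §2.2. By (4.2) and (4.3), it satisfies the hypothesis of Proposition 3.1.

Hence $\mathbb E\varphi(Y)\le0$ in the limit. This contradicts $\mathbb E_{\mathbb Q}\mathcal H\ge2$. ∎

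## 5. The local law above the mean spacing

From now on $\lambda$ is uniform in $I$ and independent of $(S,x)$. Define the local resolvent $\mathcal R=\mathcal R_z$ by
$$\mathcal Rf=(R(z)f_x)^x,\qquad \mathcal R(f,f')=\langle R(z)f_x,f'_x\rangle.$$

**Proposition 5.1.** If $\eta\to0$ and $N\eta\to\infty$, then $\mathcal R_{\lambda+i\eta}(f,f')-R_+(f,f')\to0$ in probability for all $f,f'\in C_c^\infty(\mathbb D)$.

Put $E_0=2+2\max I$. Fix a smooth radial bump $f^0\ge0$ whose spherical transform $\hat f$ is at least $1/2$ on $[0,E_0+1]$. Then $\psi_j^x(f^0)=\hat f(\lambda_j)\psi_j(x)$, where $\psi_j(x)$ is the value at the base point of $x$.

### 5.1 A control parameter

Let $w_0=(\Delta+\frac34)^{-1}f^0$ on $\mathbb D$, so that $w_0\asymp e^{-3r/2}$, and let $w=(w_0)_x$. Then $w$ and $\operatorname{Hess}w$ are bounded, and $|h_x|\le Cw$. We have
$$Dw=-(\Delta+\tfrac34)^{-1}\big(B_{h_x}w+(v_xf^0)_x\big).$$
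The source term is bounded by $C(\cosh^{-2}r)_x$. A direct computation gives
$$(\Delta+\tfrac34)(2\cosh^{-3/2}r-\cosh^{-2}r)\ge\cosh^{-2}r.$$
The maximum principle therefore gives $|Dw|\le Cw$.

Put $\Theta u=w^{1/2}(u,\nabla u)$ and $\Psi=1+\|\Theta R(z)\Theta^*\|$. Then
$$\int_{\mathbb D}w_0\big(|\mathcal Rf|^2+|\nabla\mathcal Rf|^2\big)\le C_f\Psi^2,\qquad |D\Psi|+|D\mathcal R(f,f')|\le C\Psi^2.\tag{5.1}$$
Indeed, $f_x=\Theta^*(w^{-1/2}f_x,0)$ and $DR=-RB_{h_x}R$. Moreover $D\Theta=E_1\Theta$ and $B_{h_x}=\Theta^*E_2\Theta$ for uniformly bounded multiplication operators $E_1,E_2$.

The spectrum above $E_0$ contributes $O(1)$ to $\Psi$. Thus
$$\sup_{0<\eta\le1}\Psi\le C+\mathcal C^*\nu(\lambda),\qquad \nu=\frac1N\sum_{\lambda_j\le E_0}(\Theta\psi_j\otimes\Theta\psi_j)\,\delta_{\lambda_j},\tag{5.2}$$
where $\nu$ takes values in the Hilbert–Schmidt operators. By (2.1), $\mathbb E\|\nu\|_{TV}\le C$. So $\sup_\eta\Psi$ is tight by (D). Likewise $\sup_{\eta\le1} N^{-1}\operatorname{tr}\operatorname{Im}R(z)$ is tight.

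On embedded balls, the kernel of $\mathcal R-R_{\mathbb D}(z)$ solves the homogeneous equation in both variables. By elliptic regularity it is tight in the smooth topology. So, for any possibly random scales $\eta\to0$, the triple $(\lambda,\Psi,\mathcal R)$ has subsequential limits in law.

Define
$$K(u,u')=\int_{\mathbb D}h_0(\nabla u,\nabla u'),\qquad \mathcal V(\mathcal R)(f,f')=K(\mathcal Rf,\mathcal Rf')-\mathcal R(vf,f')-\mathcal R(f,vf').$$
The derivative $D\mathcal R(f,f')$ is given by this formula with $v_x$ in place of $v$. By (5.1), the region $r>T$ contributes at most $Ce^{-T/2}\Psi^2$. Hence $D\mathcal R$ converges jointly to $\mathcal V(\mathcal R)$.

Finally,
$$\mathcal V(R_+)=0.\tag{5.3}$$
To see this, note that $vR_{\mathbb D}(z)f\in L^2$ for nonreal $z$, because $v$ is smooth up to the boundary and tangent to it. Then (2.6) gives $R_{\mathbb D}BR_{\mathbb D}=vR_{\mathbb D}-R_{\mathbb D}v$. Now let $\eta\to0$.

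### 5.2 Proof of Proposition 5.1

*Step 1: stop at the first bad scale.* Let $\eta_j=2^{J-j}\eta$ for $0\le j\le J$. By (2.2), we can choose $J$ so that $\eta_0\to0$ slowly enough for the conclusion to hold at $\eta_0$.

Let $\vartheta$ decrease smoothly from $1$ on $(-\infty,\frac14]$ to $0$ on $[\frac12,\infty)$. Put
$$q_j(x)=\frac{(\mathcal R_{\lambda+i\eta_j}-R_+)(f^0,f^0)}{\kappa\hat f(\lambda)^2},\qquad U_j(S,\lambda)=\mathbb E_x\big[1-\vartheta(|q_j(x)|)\big].$$
Given $(S,\lambda)$, run through $j=0,\dots,J-1$, stopping at $j$ with probability $1-\vartheta(U_j)$. Stop at $J$ otherwise. Let $j_*$ be the stopping index and $\pi_j(S,\lambda)$ its distribution.

If $|q_j(y)|\le\frac12$ at a unit vector $y$, the identity $\eta_j\|Rf^0_y\|^2=\operatorname{Im}\langle Rf^0_y,f^0_y\rangle$ gives $\|Rf_y^0\|_{H^1}^2\le C/\eta_j$. By (2.4) and (2.5), $\mathbb E_x|D_{h_x}q_j(y)|\le C/(N\eta_j)$ for such $y$. Therefore
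$$\mathbb E_x\sum_j|D\pi_j|\le C\sum_j\mathbb E_x|DU_j|\le\frac C{N\eta}\to0.$$
Applying Lemma 2.1 to $\sum_j\pi_jF_j$ gives
$$|\mathbb E\,(DF_j)|_{j=j_*}|\le o(1)\max_j\|F_j\|_\infty.\tag{5.4}$$

Take a subsequential limit $(\lambda,\Psi,\mathcal R)$ at the scale $\eta_{j_*}$. The law of $(\lambda,\mathcal R)$ is $G$-invariant, since $j_*$ does not depend on $x$. We will show that $\mathcal R=R_+$.

*Step 2: the imaginary part.* Consider deterministic $S\in\Omega_g$ and $z$ tending to a point of $I$, with $N\operatorname{Im}z\to\infty$ and $\operatorname{tr}\operatorname{Im}R(z)=O(N)$. Let $u$ be the centred Gaussian function on $S$ with covariance $\operatorname{Im}R(z)$. Then
$$\mathbb E_u\|u\|^2=O(N),\qquad \mathbb E_u\|(\Delta-\operatorname{Re}z)(\Delta+1)^{-1}u\|^2\le CN\operatorname{Im}z.$$
By (2.3) and the Gaussian Poincaré inequality, $\operatorname{Var}\mu_u(\varphi)\le C/(N\operatorname{Im}z)\to0$.

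So every limit of $\mathbb E_u\mu_u$ is also a limit of $\mu_u$ along realizations covered by Proposition 4.1. It therefore equals $\mathcal W_{\lambda,\sigma}$ for some number $\sigma\ge0$. Taking characteristic functions,
$$\mathbb E_xe^{-t^2\operatorname{Im}\mathcal R(f,f)/2}\to e^{-t^2\sigma\Phi(f,f)/2}\qquad\text{for all }t.$$
Hence $\operatorname{Im}\mathcal R(f,f)\to\sigma\Phi(f,f)$ in probability over $x$.

By tightness of the trace, this applies at the stopping scale. So $\operatorname{Im}\mathcal R=\sigma\Phi$ in the limit, with $\sigma$ random.

If $j_*\ge1$, then $U_{j_*-1}<\frac12$, so $|q_{j_*-1}(x)|<\frac12$ for at least half of all $x$. Halving $\eta$ decreases $\operatorname{Im}\mathcal R(f^0,f^0)$ by a factor of at most two. The case $j_*=0$ is covered by the choice of $\eta_0$. Thus $\sigma\ge\kappa/4$, and
$$\mathcal R=\operatorname{Re}R_++Q+i\sigma\Phi,$$
where $Q(y,y')$ is real, symmetric, and a $\lambda$-eigenfunction in each variable.

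*Step 3: identities can be differentiated.* Let $F$ be a real affine function of finitely many entries $\mathcal R(f,f')$, with coefficients continuous in $\lambda$. Suppose $F=0$ almost surely in the limit.

Apply (5.4) to $b\,\epsilon\sin(F/\epsilon)$, where $b$ is a compactly supported $C^1$ function of $\lambda$, $\Psi$ and finitely many entries. By (5.1), all derivatives involved are bounded. Letting $g\to\infty$ and then $\epsilon\to0$ gives $\mathbb E\,bF'[\mathcal V(\mathcal R)]=0$. Hence
$$F'[\mathcal V(\mathcal R)]=0\quad\text{almost surely}.\tag{5.5}$$

*Step 4: $Q=0$.* By Step 2 and (5.5), $\operatorname{Im}\mathcal V(\mathcal R)$ is a multiple of $\Phi$. Using (5.3) and $\sigma>0$, we get
$$K(Q(y,\cdot),\Phi(y',\cdot))+K(\Phi(y,\cdot),Q(y',\cdot))\in\mathbb C\,\Phi(y,y').\tag{5.6}$$
By invariance, this holds almost surely for any countable set of translates of $h_0$. Rotation by $\pi/4$ turns $\operatorname{Re}d\zeta^2$ into $\pm\operatorname{Im}d\zeta^2$. So (5.6) holds for the form $K^c$ defined by the complex tensor $d\zeta^2$, and for its translates by a countable dense subset of $G$.

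The complex Killing field $X=\partial_\zeta-\bar\zeta^2\partial_{\bar\zeta}$ preserves $d\zeta$ and lowers angular frequency by one. For each $n\in\mathbb Z$, the $\lambda$-eigenfunctions of frequency $n$ form a line. The field $X$ is injective on it, since the smooth solutions of $Xe=0$ of pure frequency have eigenvalues $-k(k+1)\le0$.

Choose generators $e_n$ with $e_0=\Phi(o,\cdot)$ and $Xe_n=e_{n-1}$. Rotational symmetry and $X$-invariance give
$$\Phi(y,y')=\sum_n(-1)^ne_n(y)e_{-n}(y'),\qquad K^c(e_m,e_n)=(-1)^mc_2\,\mathbf 1_{m+n=-2}.\tag{5.7}$$
Here $c_2\ne0$. Indeed, $K^c(e_{-1},e_{-1})$ is a weighted integral of $(\partial_{\bar\zeta}e_{-1})^2$, and $\partial_{\bar\zeta}e_{-1}$ is a nonzero multiple of a real radial function.

Comparing Fourier coefficients, (5.7) gives $X_{y'}^2K^c(u,\Phi(y',\cdot))=c_2u(y')$ for every $\lambda$-eigenfunction $u$ with $\int w_0|\nabla u|^2<\infty$. Apply $X_y^2X_{y'}^2$ to (5.6) and use $X_{y'}\Phi=-X_y\Phi$. We obtain
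$$(X_y^2+X_{y'}^2)Q\in\mathbb C\,X_y^4\Phi,\tag{5.8}$$
and the same holds for a dense set of conjugates of $X$.

The element $X$ is nilpotent in $\mathfrak{sl}_2(\mathbb C)$. So the conjugates of $X^2$ and of $X^4$ span irreducible submodules $V_5$ and $V_9$ of the enveloping algebra, of dimensions $5$ and $9$. The map $P\mapsto P_y\Phi$ on $V_9$ is equivariant and nonzero, hence injective.

Suppose the left side of (5.8) is nonzero for one conjugate. It is then nonzero for all nearby conjugates, and their fourth powers span $V_9$. The left sides would thus span a space of dimension $9$. But they lie in a linear image of $V_5$, which is a contradiction.

Therefore $(P_y+P_{y'})Q=0$ for all $P\in V_5$. The rotation average of the square of a parabolic Killing field lies in $V_5$ and is a nonzero multiple of $\Delta-3\partial_\theta^2$. For this operator, $P_y+P_{y'}$ multiplies $e_m\otimes e_n$ by $2\lambda+3m^2+3n^2>0$. Hence $Q=0$.

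*Step 5: conclusion.* Apply (5.5) to $F=\operatorname{Re}(\mathcal R-R_+)(f,f')$. With (5.3), this gives
$$(\kappa^2-\sigma^2)K(\Phi f,\Phi f')=0.$$
By (5.7), the last factor is not identically zero. So $\sigma=\kappa$ and $\mathcal R=R_+$.

In particular $\mathbb EU_{j_*}\to0$. Since $U_{j_*}>\frac14$ whenever $j_*<J$, we have $j_*=J$ with probability tending to one. ∎

## 6. No loss of variance

As a function of $\lambda\in\mathbb R$, the quantity $\operatorname{Im}\mathcal R_{\lambda+i\eta}(f^0,f^0)$ is nonnegative and has integral $\pi\|f^0_x\|^2$. The expectation of this integral tends to $\pi\|f^0\|^2=\int\kappa\hat f^2$, where $\kappa=0$ below $1/4$. Proposition 5.1 holds on every compact subinterval of $(1/4,\infty)$. So Scheffé's lemma gives
$$\mathbb E\int_{\mathbb R}\big|\operatorname{Im}\mathcal R_{\lambda+i\eta}(f^0,f^0)-\kappa\hat f^2\big|\,d\lambda\to0\qquad(\eta\to0,\ N\eta\to\infty).\tag{6.1}$$

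Let $n_j$ be the number of eigenvalues within $1/N$ of $\lambda_j$.

**Lemma 6.1.**
$$\lim_{M\to\infty}\limsup_g\ \mathbb E\,\frac1N\sum_{\lambda_j\le E_0}\Big(\psi_j(x)^2\mathbf 1_{\psi_j(x)^2>M}+\mathbf 1_{n_j>M}\Big)=0.$$

*Proof.* It suffices to treat any sequence $M=M_g\to\infty$ with $M\le N$. Take $\eta=\sqrt M/N$ and write
$$p(\lambda)=\operatorname{Im}\mathcal R_{\lambda+i\eta}(f^0,f^0)=\frac1N\sum_j\frac{\eta\,\hat f(\lambda_j)^2\psi_j(x)^2}{(\lambda-\lambda_j)^2+\eta^2}.$$
If $\lambda_j\le E_0$ and $\psi_j(x)^2>M$, then $p\ge c\sqrt M$ on $[\lambda_j-\eta,\lambda_j+\eta]$. The $j$-th term has integral at least $c\psi_j(x)^2/N$ over that interval. So the first sum is at most $C\int p\,\mathbf 1_{p\ge c\sqrt M}$, whose expectation tends to zero by (6.1). This bound does not depend on the eigenbasis. The second sum is treated in the same way, with $\mathbb E_xp$ in place of $p$. ∎

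*Proof of Theorem 1(b).* For fixed $M$, part (a) gives $\mathbb E_x\min(\psi_j^2,M)\le\sigma_j^2+o(1)$, uniformly in $j$. Hence
$$0\le1-\sigma_j^2\le\mathbb E_x\big[\psi_j^2\mathbf 1_{\psi_j^2>M}\big]+o(1).$$
By Lemma 6.1, $N^{-1}\sum_{\lambda_j\in I}(1-\sigma_j^2)\to0$ in probability. Enlarging $\epsilon_g$ completes the proof. ∎

We will also need to improve the weak-type bound on $\Psi$.

**Lemma 6.2.** If $c/N\le\operatorname{Im}z\le1$, then $\lim_{L\to\infty}\limsup_gL\,\mathbb P(\Psi>L)=0$.

*Proof.* By Caccioppoli's inequality, $\|\Theta\psi_j\|^2\le C\int w_0(\psi_j^x)^2$ for $\lambda_j\le E_0$. The right side is a multiple of an average of translates of $\psi_j(x)^2$. By Jensen's inequality, it inherits the uniform integrability in Lemma 6.1.

Split the measure in (5.2) as $\nu=\nu_1+\nu_2$, where $\nu_1$ keeps the indices with $\|\Theta\psi_j\|^2\le M$ and $n_j\le M$. Then $\limsup_g\mathbb E\|\nu_2\|_{TV}\le\epsilon(M)$, with $\epsilon(M)\to0$.

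The Poisson integral of $\nu_1$ at height $c/N$ is bounded by $C_M$ in both $L^\infty$ and $L^1$, hence in $L^2$. The two parts of (D) give
$$\limsup_g\mathbb P(\Psi>L)\le C_ML^{-2}+C\epsilon(M)L^{-1}.$$
Multiply by $L$, let $L\to\infty$, and then let $M\to\infty$. ∎

## 7. Proof of Theorem 2

Put $t_j=N\kappa(\lambda_j-\lambda)$. For $\operatorname{Im}\omega>0$, let $z=\lambda+\omega/(N\kappa)$ and define
$$M_g(\omega)=\kappa^{-1}(\mathcal R_z-\operatorname{Re}R_+),\qquad s_g(\omega)=\hat f(\lambda)^{-2}\,\mathbb E_xM_g(\omega)(f^0,f^0).$$
Note that $\kappa^{-1}\mathcal R_z=\sum_j\psi_j^x\otimes\psi_j^x/(t_j-\omega)$.

*Step 1: the microscopic limit.* Averaging over $\lambda$ and using (2.1) shows that $\sum\delta_{t_j}$ has bounded intensity on bounded sets, and that
$$\mathbb E\sum_{|t_j|>T}|t_j|^{-2}\le C/T\qquad(1\le T\le N).\tag{7.1}$$

For fixed $T$, the expected number of indices with $|t_j|\le T$ that are exceptional in Theorem 1(b), applied to a slightly larger interval, is $o(1)$. Given $(S,\lambda)$, Proposition 4.1 shows that the remaining $\psi_j^x$ with $|t_j|\le T$ have joint limit $\mathcal W_{\lambda,\Sigma}$ with $\Sigma_{jj}=1$. No variance is lost, so their squares are uniformly integrable. Orthogonality then gives $\Sigma=\mathrm{Id}$.

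Thus, in any subsequential limit, the points $t_j$ carry marks $W_j$. Given $\lambda$ and the spectral data, these are independent copies of $W_\lambda$.

As $g\to\infty$ and then $y\to\infty$, we have $M_g(iy)\to i\Phi$ in probability, by Proposition 5.1. We also have $s_g(iy)\to i$. The imaginary part is given by (6.1). The real part follows from the weak-type bound in (D), applied to the error in (6.1) averaged over $x$.

By (7.1), the differences $M_g(\omega)-M_g(iy)$ and $s_g(\omega)-s_g(iy)$ converge to the corresponding absolutely convergent sums over the limiting points. Letting $y\to\infty$, we obtain joint subsequential limits $M$ and $s$ with
$$M(\omega)=s(\omega)\Phi+\sum_j\frac{W_j\otimes W_j-\Phi}{t_j-\omega},\qquad \operatorname{Im}s(\omega)=\sum_j\operatorname{Im}\frac1{t_j-\omega}.\tag{7.2}$$
The first series converges in $L^2$ given $(\lambda,s)$. So $s$ is a Nevanlinna function with representing measure $\sum\delta_{t_j}$, and $\mathbb E\operatorname{Im}s(\omega)<\infty$.

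*Step 2: limits of derivatives.* Take $f$ radial and $f'$ of the form $p(r)\cos2\theta$, both with nonzero, nonnegative radial profiles supported near $o$. Then $\Phi(f,f')=0$. By (5.7), $K_0:=K(\Phi f,\Phi f')\ne0$ for all $\lambda\in I$. Wick's formula gives
$$\mathbb E\big[W(f)W(f')K(W,W)\big]=2K_0.\tag{7.3}$$

Fix $\omega$. Let $A_g=M_g(\omega)(f,f')$, with limit $A=\sum_jW_j(f)W_j(f')/(t_j-\omega)$. By §5.1, $DA_g$ converges to $\dot A=\kappa^{-1}\mathcal V(\operatorname{Re}R_++\kappa M)(f,f')$. Expanding and using the real and imaginary parts of (5.3),
$$\dot A=\kappa\big(K_0+K(Mf,Mf')\big)+\mathcal L(M),$$
where $\mathcal L$ is linear and $\mathcal L(\Phi)=0$. From (7.2) and (7.3),
$$\mathbb E[\dot A\mid\lambda,s]=\kappa K_0\big(1+s(\omega)^2+s'(\omega)\big).\tag{7.4}$$

Up to an additive constant, $s_g$ equals $(N\kappa\hat f(\lambda)^2)^{-1}\operatorname{tr}[\hat f(\Delta)^2(\Delta-z)^{-1}]$. For such traces,
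$$D\operatorname{tr}\phi(\Delta)=-N^{-1}\sum_j\phi'(\lambda_j)K(\psi_j^x,\psi_j^x).$$
The terms in which the derivative falls on $\hat f^2$ contribute $O(N^{-1}\log N)$ in $L^1$. By (7.1), $Ds_g(\omega')$ therefore converges to
$$\dot s(\omega')=\kappa\sum_j\frac{K(W_j,W_j)}{(t_j-\omega')^2}.$$
By (7.3), for any nonreal $\omega'$,
$$\mathbb E[A\,\dot s(\omega')\mid\lambda,s]=2\kappa K_0\,\Pi(\omega'),\tag{7.5}$$
where
$$\Pi(\omega')=\sum_j\frac1{(t_j-\omega)(t_j-\omega')^2}=\partial_{\omega'}\frac{s(\omega)-s(\omega')}{\omega-\omega'}.$$

*Step 3: the loop equations.* Let $H$ be a compactly supported $C^1$ function of $s_g(\omega_0),\dots,s_g(\omega_p)$, where $\omega_0=\omega$ and all $\omega_a$ lie in the upper half-plane. Let $b:\mathbb C\to\mathbb C$ be a smooth bounded truncation of the identity. Let $\vartheta$ be a smooth cutoff equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Apply Lemma 2.1 to
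$$(\kappa K_0)^{-1}\,H\,b(A_g)\,\vartheta(\Psi/L),$$
with $\Psi$ evaluated at $z=\lambda+\omega/(N\kappa)$.

By (5.1), the derivative of the last factor contributes at most $CL\,\mathbb P(\Psi\ge L)$. By Lemma 6.2, this vanishes as $g\to\infty$ and then $L\to\infty$.

The other terms are uniformly integrable for fixed $L$. On the support of the cutoffs, $DA_g$ is bounded. The number of $j$ with $|t_j|\le T$ is bounded there too, and for these indices $|K(\psi_j^x,\psi_j^x)|\le C\|\Theta\psi_j\|^2\le C_T\Psi$. The remaining part of $Ds_g$ is controlled by (7.1).

In the limit, (7.2) bounds the conditional expectations of $|\dot A|$, $|A|^2$ and $|\dot s(\omega_a)|^2$ on the support of $H$. So dominated convergence removes the cutoff in $\Psi$ and then the truncation $b$. Using (7.4) and (7.5), we obtain
$$\mathbb E\Big[\big(s(\omega)^2+s'(\omega)+1\big)H+2\sum_a\big(\partial_aH\,\Pi(\omega_a)+\bar\partial_aH\,\Pi(\bar\omega_a)\big)\Big]=0.\tag{7.6}$$

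Write $s=s(\omega)$, and note that $|s'(\omega)|+|\Pi(\omega')|\le C_{\omega,\omega'}\operatorname{Im}s$. In (7.6), take $H=\bar s^2(1+|s|^2)^{(k-2)/2}\vartheta(|s|/L)$ and let $L\to\infty$. This gives
$$\mathbb E|s|^{k+2}\le C_k\,\mathbb E\big[(1+\operatorname{Im}s)(1+|s|)^k\big],\qquad k=0,1,2,\dots$$
Since $\mathbb E\operatorname{Im}s<\infty$, all moments are finite by induction.

Hence (7.6) extends to polynomials $H$ in the $s(\omega_a)$ and their conjugates. Together with its complex conjugate, this is the hierarchy in (C). Every subsequential limit of $\sum\delta_{t_j}$ is therefore $\mathrm{Sine}_1$. In other words, $\mathbb E\,\Xi_S$ converges to the law of $\mathrm{Sine}_1$.

*Step 4: individual surfaces.* Shifting $\lambda$ by $t/(N\kappa(\lambda))$ changes its law by $o(1)$ in total variation. So every limit in distribution of $\Xi_S$ is a random translation-invariant law whose mean is $\mathrm{Sine}_1$. That process is ergodic, since its Pfaffian correlation functions factorize at large separation [Me]. It is therefore extremal among translation-invariant laws, and the limit equals $\mathrm{Sine}_1$ almost surely. ∎
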